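\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rep}{\operatorname{rep}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\underline{\dim}\,}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ee}{\mathbf e}
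\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}

\begin{document}
\title[Deciding semi-stability and local semi-simplicity]{On deciding semi-stability and local semi-simplicity of quiver representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithmic answer, for all acyclic quivers, to Kac's problem of describing the locally semi-simple representations. Polynomially many field operations suffice to recognize them, and also to decide semi-stability for a weight written in binary. Over the rational numbers, we prove that these problems and the membership problem for Brascamp--Lieb polytopes are polynomial-time equivalent to polynomial identity testing. In particular, all of them can be solved in randomized polynomial time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Unless another field is named, we work over an algebraically closed field $K$ of characteristic zero. Quivers are finite and acyclic, and representations have finite dimension. A \emph{polynomial algorithm} is a deterministic algorithm with polynomially many steps, where an arithmetic operation or a zero test in the ground field counts as one step. The quiver is always part of the input, and weights are written in binary.

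A $\beta$-dimensional representation $V$ of a quiver $Q$ is locally semi-simple when $\SL(\beta)V$ is closed, and nilpotent when the closure of $\SL(\beta)V$ contains zero. Kac \cite{Kac} reduced the classification of representations to a semi-simple and a nilpotent problem, and he asked for a description of the locally semi-simple representations. By results of King \cite{K} and Shmelkin \cite{Shm}, they are the direct sums of representations that are stable for one common weight. The difficulty is to tell whether such a weight exists. For tame quivers, Chindris and Kline \cite{CK1} proved that it exists exactly when $\End_Q(V)$ is semi-simple, and they showed that this criterion fails for every wild quiver. Our first result applies to all quivers.

\begin{theorem}\label{kac-thm}
There is a polynomial algorithm which, given a representation $V$ of a quiver $Q$ with dimension vector $\beta$:
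\begin{enumerate}
\item decides whether $V$ is locally semi-simple and, if it is, finds a weight for which all indecomposable direct summands of $V$ are stable;
\item decides whether $V$ is nilpotent;
\item finds a point of the unique closed orbit in $\overline{\SL(\beta)V}$.
\end{enumerate}
\end{theorem}

For a given weight $\theta$, semi-stability can be decided with the algorithms for non-commutative rank of \cite{GGOW1, IQS, HH}; see \cite{CK2, Hus, IOS}. The running time is then polynomial in the entries of $\theta$, and hence exponential in their number of digits. This does not suffice for Kac's problem, where the only suitable weights may be exponentially large (see Section \ref{hard-sec}; compare \cite{DM}). We remove this restriction.

\begin{theorem}\label{weight-thm}
There is a polynomial algorithm which, given a representation $V$ and a weight $\theta$:
\begin{enumerate}
\item finds the smallest subrepresentation $U\leq V$ at which $\theta(\dv U)$ is maximal, and so decides whether $V$ is $\theta$-semi-stable;
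\item decides whether $V$ is $\theta$-stable, and whether it is a direct sum of $\theta$-stable representations.
\end{enumerate}
Part (1) holds over every field.
\end{theorem}

For star-shaped quivers, semi-stability is the finiteness condition for the Brascamp--Lieb inequalities \cite{BCCT}. Garg, Gurvits, Oliveira and Wigderson \cite{GGOW2} decide this condition in time polynomial in the common denominator of the exponents, and they leave open whether time polynomial in the bit size is possible. To the best of our knowledge, this was known only when all target spaces have dimension one \cite{Bar} or at most two \cite{FSG, HIOS}. For general quivers, it was known when all arrows act by maps of rank one \cite{IOS}.

Over a finite field, Theorem \ref{weight-thm}(1) gives polynomial time in the ordinary sense. Over $\QQ$, the numbers that occur can become very long. It turns out that this is a feature of the problems themselves, whose bit complexity we determine up to polynomial-time reductions.

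\begin{theorem}\label{pit-thm}
For inputs with rational entries, each of the following problems is polynomial-time Turing equivalent to polynomial identity testing for arithmetic circuits:
\begin{enumerate}
\item given $V$ and $\theta$, decide whether $V$ is $\theta$-semi-stable;
\item given $V$ and $\theta$, decide whether $V$ is $\theta$-stable;
\item given $V$, decide whether $V$ is locally semi-simple;
\item given $V$, decide whether $V$ is nilpotent;
\item given a Brascamp--Lieb datum, decide whether its constant is finite.
\end{enumerate}
This remains true for (5) when all target spaces have dimension at most three. In particular, all five problems can be solved in randomized polynomial time.
\end{theorem}

Thus the question of \cite{GGOW2} has a positive answer if random bits are allowed. A deterministic polynomial-time test over $\QQ$ for any one of the five problems would imply new circuit lower bounds, by \cite{KI}. In contrast, the criterion of \cite{CK1} for tame quivers only requires linear algebra of polynomial bit complexity.

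Our algorithm is modelled on the theory of network flows, and several of its ingredients have ancestors. Cut capacities given by ranks appear in \cite{ADT}. The augmentation step is a relative of the Wong sequence method of \cite{IKQS, IQS}, combined with Wedderburn's rank reduction. The layers of Section \ref{layer-sec} resemble the successive spanning forests of \cite{NI}. Reading capacities one digit at a time goes back to \cite{EK, Gab}, and the description of all minimum cuts is a linear version of \cite{PQ}. The lower bound uses von Staudt's idea of doing arithmetic with subspaces. The main new point is that the residual network, which a priori has exponential size, can be compressed after each digit without changing its small cuts.

The paper is organized as follows. Section \ref{background-sec} collects the facts we use from invariant theory and complexity theory. In Section \ref{cut-sec} we solve a minimum cut problem on the lattice of subspaces of a vector space. Theorems \ref{kac-thm} and \ref{weight-thm} are deduced from this in Section \ref{proof-sec}, and Theorem \ref{pit-thm} is proved in Section \ref{pit-sec}.

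\section{Background}\label{background-sec}
Let $Q$ be a quiver with vertex set $Q_0$ and arrow set $Q_1$. An arrow $a$ goes from $ta$ to $ha$. The representations with dimension vector $\beta$ form the vector space
\[
\rep(Q,\beta)=\prod_{a\in Q_1}\Mat_{\beta(ha)\times\beta(ta)}(K),
\]
on which $\GL(\beta)=\prod_x\GL(\beta(x),K)$ and $\SL(\beta)=\prod_x\SL(\beta(x),K)$ act by change of basis. We always discard the vertices with $\beta(x)=0$, and we put $n=\sum_x\beta(x)$. The standard basis vectors of $\ZZ^{Q_0}$ are denoted by $\ee_x$.

\subsection{Semi-stable and locally semi-simple representations}
A \emph{weight} is a vector $\theta\in\ZZ^{Q_0}$. We write $\theta(\gamma)=\sum_x\theta(x)\gamma(x)$ and $\chi_\theta(g)=\prod_x\det(g(x))^{\theta(x)}$. A \emph{semi-invariant of weight $\theta$} is a polynomial $f$ on $\rep(Q,\beta)$ with $gf=\chi_\theta(g)f$ for all $g\in\GL(\beta)$. The semi-invariants span the ring of $\SL(\beta)$-invariants.

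\begin{definition}
A representation $V$ is \emph{$\theta$-semi-stable} if $\theta(\dv V)=0$ and $\theta(\dv U)\leq 0$ for all $U\leq V$. It is \emph{$\theta$-stable} if moreover $V\neq0$ and the inequality is strict for $0\neq U\neq V$. It is \emph{$\theta$-polystable} if it is a direct sum of $\theta$-stable representations.
\end{definition}

The $\theta$-semi-stable representations form an abelian category whose simple objects are the $\theta$-stable ones. The subobjects of $V$ in this category are the $U\leq V$ with $\theta(\dv U)=0$. We call these subrepresentations \emph{$\theta$-tight}.

\begin{theorem}\label{git-thm}
Let $V\in\rep(Q,\beta)$.
\begin{enumerate}
\item \cite{K} $V$ is $\theta$-semi-stable if and only if $f(V)\neq0$ for some semi-invariant $f$ of weight $d\theta$ with $d\geq1$.
\item \cite{K, Shm}, \cite[Section 2.2]{CK1} $V$ is locally semi-simple if and only if it is $\theta$-polystable for some weight $\theta$.
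\end{enumerate}
\end{theorem}

Consider the rational polyhedral cone
\[
\Sigma(V)=\{\theta\in\RR^{Q_0}\mid \theta(\beta)=0 \text{ and } \theta(\dv U)\leq0\text{ for all }U\leq V\}.
\]
Semi-invariants of weight zero are constant because $Q$ is acyclic, and those of non-zero weight vanish at the origin. So Theorem \ref{git-thm}(1) gives
\begin{equation}\label{null-eq}
V\text{ is nilpotent}\iff\Sigma(V)=\{0\}.
\end{equation}

\subsection{Brascamp--Lieb data}
A \emph{Brascamp--Lieb datum} consists of surjective linear maps $B_j:H\to H_j$ between non-zero Euclidean spaces and exponents $p_j\geq0$, for $1\leq j\leq m$. Its \emph{constant} is the least $C\in[0,\infty]$ such that
\[
\int_H\prod_j(f_j\circ B_j)^{p_j}\leq C\prod_j\Big(\int_{H_j}f_j\Big)^{p_j}
\]
for all non-negative integrable functions $f_j$ on $H_j$.

\begin{theorem}\cite{BCCT}\label{bl-thm}
The constant is finite if and only if $\dim U\leq\sum_jp_j\dim B_jU$ for every subspace $U\subseteq H$, with equality for $U=H$.
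\end{theorem}

For fixed maps $B_j$, the vectors $(p_j)$ satisfying these conditions form the \emph{Brascamp--Lieb polytope}.

\subsection{Algorithms}
The size of a representation is $n+|Q_1|$. Kernels, images, sums, intersections and complements of subspaces are computed by polynomial algorithms, using Gaussian elimination. So is the subalgebra generated by a set of matrices. We also need the equivalence of separation and optimization.

\begin{theorem}\cite[Theorem 6.4.9 and Section 6.5]{GLS}\label{gls-thm}
Let $P\subseteq\RR^k$ be a polytope defined by rational inequalities, each of bit size at most $\varphi$. Suppose that an oracle decides whether a given rational point lies in $P$ and, if not, returns one of these inequalities that the point violates. Then, for a rational linear form $c$, one can find a vertex of $P$ maximizing $c$, or detect that $P$ is empty, with a number of bit operations and oracle calls polynomial in $k$, $\varphi$ and the bit size of $c$.
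\end{theorem}

\emph{Polynomial identity testing} (PIT) is the problem of deciding whether a circuit with gates $+,-,\times$ and inputs $1,z_1,\ldots,z_r$ computes the zero element of $\ZZ[z_1,\ldots,z_r]$. A circuit with no variables is a \emph{straight-line program}. It is a sequence of integers $\alpha_1=1,\alpha_2,\ldots,\alpha_m$, given by instructions $\alpha_i=\alpha_j\pm\alpha_k$ or $\alpha_i=\alpha_j\alpha_k$ with $j,k<i$.

\begin{theorem}\label{slp-thm}
Deciding whether $\alpha_m=0$ for a straight-line program is polynomial-time equivalent to PIT \cite[Section 2]{ABKM}, and it can be done in randomized polynomial time \cite{Sch}.
\end{theorem}

\section{Minimum cuts in linear networks}\label{cut-sec}
In this section $F$ is an arbitrary field. We fix an $F$-vector space $W$ of dimension $N\geq2$, a vector $s\in W$, and a linear form $t\in W^*$ with $t(s)=0$.

\begin{definition}
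A \emph{cut} is a subspace $U$ with $s\in U\subseteq\ker t$. A \emph{network} is a $p\times q$ matrix $X$ with entries in $\End_F(W)$, that is, a linear map $X:W^q\to W^p$. Its \emph{size} is $\max(p,q)$. For a cut $U$, let $X[U]:U^q\to(W/U)^p$ be the induced map. The \emph{capacity} of $U$ is
\[
c_X(U)=\rank X[U].
\]
\end{definition}

\begin{example}
Let $W$ have as a basis the nodes of a directed graph. Let $s$ be one node and $t$ the coordinate of another. Let $X$ be diagonal, with one entry for each arc $v\to v'$, namely the matrix unit that sends $v$ to $v'$. If a cut $U$ is spanned by a set of nodes, then $c_X(U)$ counts the arcs that leave this set.
\end{example}

A subspace $U$ is \emph{invariant} under $\cS\subseteq\End_F(W)$ if $AU\subseteq U$ for all $A\in\cS$. Our goal is the following result.

\begin{theorem}\label{cut-thm}
Let $X_1,\ldots,X_m$ be networks, let $w_1,\ldots,w_m$ be non-negative integers written in binary, and put $c=\sum_iw_ic_{X_i}$. A polynomial algorithm computes a subspace $\cS\subseteq\End_F(W)$ such that a cut minimizes $c$ if and only if it is $\cS$-invariant.
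\end{theorem}

Capacities add under block diagonal sums: $c_{X\oplus Y}=c_X+c_Y$. For $a\in F^p$ and $b\in F^q$, put
\[
X(a,b)=\sum_{i,j}a_ib_jX_{ij}\in\End_F(W).
\]
We write $b\otimes w=(b_1w,\ldots,b_qw)\in W^q$, and $a^T:W^p\to W$ for the map $(v_i)\mapsto\sum_ia_iv_i$. Thus $X(a,b)w=a^TX(b\otimes w)$.

The \emph{restriction} of $X$ to subspaces $R\subseteq F^p$ and $C\subseteq F^q$ is the network with entries $X(a,b)$, where $a$ and $b$ run through bases of $R$ and $C$. Multiplying a network on either side by a scalar matrix does not increase capacities. Hence the capacities of a restriction do not depend on the bases, and they are monotone in $R$ and $C$.

\subsection{Layers}\label{layer-sec}
We first single out the operators that occur in a network many times independently. Let $X$ be a $p\times q$ network and $r\geq1$. Start with $R_0=F^p$ and $C_0=F^q$. Given $R_j$ and $C_j$, let
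\[
\cS_j=\operatorname{span}\{X(a,b)\mid a\in R_j,\ b\in C_j\}.
\]
Choose a set $\Pi_j\subseteq R_j\times C_j$ of at most $N^2$ pairs whose values span $\cS_j$. We call $\Pi_j$ the \emph{$j$-th layer}. Then put
\begin{align*}
R_{j+1}&=\{a'\in R_j\mid X(a',b)=0\text{ for all }(a,b)\in\Pi_j\},\\
C_{j+1}&=\{b'\in C_j\mid X(a,b')=0\text{ for all }(a,b)\in\Pi_j\}.
\end{align*}
Carrying this out up to $j=r$ takes a number of steps polynomial in $N$, $p$, $q$ and $r$. We have $\cS_0\supseteq\cS_1\supseteq\cdots\supseteq\cS_r$, and
\begin{equation}\label{orth-eq}
X(a,b')=0\qquad\text{if }(a,b)\in\Pi_i,\ (a',b')\in\Pi_j\text{ and }i\neq j.
\end{equation}
Each stage imposes at most $N^4$ linear conditions on each side. So $R_r$ and $C_r$ have codimension at most $rN^4$.

\begin{lemma}\label{layer-lemma}
Let $U$ be a cut.
\begin{enumerate}
\item Let $Y$ be the restriction of $X$ to subspaces $R$ and $C$ with $\Pi_j\subseteq R\times C$ for all $j<r$; for instance, $Y=X$. If $c_Y(U)<r$, then $U$ is $\cS_r$-invariant.
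\item If $U$ is $\cS_r$-invariant, then $c_X(U)\leq rN^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $U$ is not $\cS_r$-invariant. For each $j<r$ we have $\cS_r\subseteq\cS_j$, so there is a pair $(a_j,b_j)\in\Pi_j$ with $X(a_j,b_j)U\not\subseteq U$. By \eqref{orth-eq}, the $r\times r$ network $(X(a_i,b_j))_{i,j}$ is diagonal. Its capacity at $U$ is therefore at least $r$. It is obtained from $Y$ by multiplying with scalar matrices, so $c_Y(U)\geq r$.

(2) Choose bases of $F^p$ and $F^q$ that extend bases of $R_r$ and $C_r$. The part of $X[U]$ indexed by $R_r\times C_r$ is zero. The remaining columns contribute at most $rN^4\dim U$ to the rank, and the remaining rows contribute at most $rN^4\dim W/U$.
\end{proof}

\subsection{Augmentation}
Next we describe the analogue of sending one unit of flow and passing to the residual network.

\begin{lemma}\label{move-lemma}
Let $X$ be a $p\times q$ network.
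\begin{enumerate}
\item Let $Z\in\Mat_{q\times p}(F)$ be such that $1-ZX$ is invertible on $W^q$, and put $X'=X(1-ZX)^{-1}$. Then $c_{X'}=c_X$.
\item Suppose that $\rho=t(X(a,b)s)\neq0$. Put $\sigma=b\otimes s\in W^q$ and $\tau=t\circ a^T\in(W^p)^*$, and define $Y:W^q\to W^p$ by
\[
Yv=Xv-\rho^{-1}\tau(Xv)\,X\sigma.
\]
Then $c_Y(U)=c_X(U)-1$ for every cut $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\ker X[U]=\{u\in U^q\mid Xu\in U^p\}$. Since $Z$ is a scalar matrix, $ZU^p\subseteq U^q$. Hence $1-ZX$ maps $\ker X[U]$ into $\ker X'[U]$. Its inverse is $1+ZX'$, which maps $\ker X'[U]$ into $\ker X[U]$ for the same reason. So the two kernels have the same dimension.

(2) Since $s\in U$, we have $\sigma\in U^q$. Since $t(U)=0$, the form $\tau$ descends to $(W/U)^p$. The map $Y[U]$ is $X[U]$ followed by the projection onto $\ker\tau$ along the vector $X[U]\sigma$. Hence $\im Y[U]=\im X[U]\cap\ker\tau$. This is a hyperplane in $\im X[U]$, because $\tau(X\sigma)=\rho\neq0$.
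\end{proof}

\begin{prop}\label{aug-prop}
There is a polynomial algorithm which, given a network $X$, returns one of the following:
\begin{enumerate}
\item a network $Y$ of the same size with $c_Y=c_X-1$;
\item a cut $U$ with $c_X(U)\leq N^6$.
\end{enumerate}
\end{prop}

\begin{proof}
Compute the layers of $X$ with $r=N$. The smallest $\cS_N$-invariant subspace containing $s$ is $U=\sum_{l=0}^{N-1}\cS_N^{\,l}s$. If $t(U)=0$, then $U$ is a cut, and $c_X(U)\leq N^6$ by Lemma \ref{layer-lemma}(2).

Otherwise $t(\cS_N^{\,l}s)\neq0$ for some $l$ with $1\leq l<N$. As $\cS_N\subseteq\cS_j$ for all $j<N$, we get $t(\cS_{l-1}\cdots\cS_0s)\neq0$. So there are pairs $(a_j,b_j)\in\Pi_j$ such that the operators $A_j=X(a_j,b_j)$ satisfy
\[
t(A_{l-1}\cdots A_0s)\neq0.
\]
To find them, compute for $j=1,\ldots,l$ a basis of $\cS_{j-1}\cdots\cS_0s$ consisting of such products $A_{j-1}\cdots A_0s$. Each basis is selected from at most $N^3$ vectors obtained from the previous one.

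Now put $Z=\sum_{j=0}^{l-2}b_{j+1}a_j^T\in\Mat_{q\times p}(F)$. By \eqref{orth-eq}, for $w\in W$ we have
\[
ZX(b_j\otimes w)=b_{j+1}\otimes A_jw\quad(0\leq j\leq l-2),\qquad ZX(b_{l-1}\otimes w)=0.
\]
The image of $ZX$ lies in $\sum_jb_j\otimes W$, so $ZX$ is nilpotent. Let
\[
X'=X(1-ZX)^{-1}=X\sum_{k\geq0}(ZX)^k.
\]
Using \eqref{orth-eq} once more, we obtain
\[
X'(a_{l-1},b_0)=\sum_{k=0}^{l-1}X(a_{l-1},b_k)A_{k-1}\cdots A_0=A_{l-1}\cdots A_0.
\]
We have $c_{X'}=c_X$ by Lemma \ref{move-lemma}(1). Applying Lemma \ref{move-lemma}(2) to $X'$ and the pair $(a_{l-1},b_0)$ gives $Y$.
\end{proof}

\subsection{Compression}
The important feature of the next result is that its bound does not involve the size of $X$.

\begin{prop}\label{comp-prop}
Let $X$ be a network and $h\geq1$. In a number of steps polynomial in $N$, $h$ and the size of $X$, one can compute a network $Y$ of size at most $3hN^6$ such that
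\[
\min(c_Y(U),h)=\min(c_X(U),h)\qquad\text{for every cut }U.
\]
\end{prop}

\begin{proof}
Compute the layers of $X$ with $r=h$. Choose complements $F^p=R'\oplus R_h$ and $F^q=C'\oplus C_h$, and put
\[
R''=\{a\in R_h\mid X(a,C')=0\},\qquad C''=\{b\in C_h\mid X(R',b)=0\}.
\]
The spaces $R'$ and $C'$ have dimension at most $hN^4$. Therefore $R''\subseteq F^p$ and $C''\subseteq F^q$ have codimension at most $hN^4+hN^6$. By construction,
\begin{equation}\label{border-eq}
X(a,b)\in\cS_h\qquad\text{whenever }a\in R''\text{ or }b\in C''.
\end{equation}
Let $R$ be spanned by a complement of $R''$ in $F^p$ together with the first components of all pairs in $\Pi_0,\ldots,\Pi_{h-1}$. Define $C$ in the same way from $C''$ and the second components. Both spaces have dimension at most $hN^2+hN^4+hN^6\leq3hN^6$. Let $Y$ be the restriction of $X$ to $R$ and $C$.

Let $U$ be a cut. If $c_Y(U)\geq h$, then $c_X(U)\geq h$ as well. Suppose that $c_Y(U)<h$. Then $U$ is $\cS_h$-invariant by Lemma \ref{layer-lemma}(1). Extend the bases of $R$ and $C$ to bases of $F^p$ and $F^q$, using vectors of $R''$ and $C''$. By \eqref{border-eq}, in these bases $X[U]$ is the matrix $Y[U]$ bordered by zeros. Hence $c_X(U)=c_Y(U)$.
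\end{proof}

\subsection{Scaling}
We can now process the multiplicities $w_i$ one binary digit at a time.

\begin{proof}[Proof of Theorem \ref{cut-thm}]
Let $M$ be $N$ times the sum of the sizes of the $X_i$, so that $\sum_ic_{X_i}(U)\leq M$ for every cut $U$. Put
\[
g=N^6,\qquad h=(g+1)N^5+2g+M.
\]
Choose $\ell$ minimal with $hw_i<2^\ell$ for all $i$. For $0\leq j\leq\ell$, set
\[
c^{(j)}=\sum_i\big\lfloor hw_i/2^{\ell-j}\big\rfloor\,c_{X_i}.
\]
Then $c^{(0)}=0$ and $c^{(\ell)}=hc$. Moreover $c^{(j+1)}=2c^{(j)}+c_{D_j}$, where $D_j$ is the block diagonal sum of those $X_i$ for which $\lfloor hw_i/2^{\ell-j-1}\rfloor$ is odd.

We construct networks $Y_j$ of size at most $3hN^6$ and integers $k_j$ such that:
\begin{enumerate}
\item[(a)] $\min(c_{Y_j}(U),h)=\min(c^{(j)}(U)-k_j,h)$ for every cut $U$;
\item[(b)] $c_{Y_j}(U)\leq g$ for some cut $U$.
\end{enumerate}
Start with $Y_0=0$ and $k_0=0$. Given $Y_j$ and $k_j$, let $X=Y_j\oplus Y_j\oplus D_j$. By (b), some cut has $c_X(U)\leq2g+M$. Apply Proposition \ref{aug-prop} to $X$, then to the network it returns, and so on, until it returns a cut. Capacities are non-negative, so this happens after $e\leq2g+M\leq h$ augmentations. We obtain a network $X'$ with $c_{X'}=c_X-e$ and with $c_{X'}(U)\leq g$ for some cut $U$. Put $k_{j+1}=2k_j+e$. For every cut $U$ we have
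\begin{align*}
c_{X'}(U)&=2c_{Y_j}(U)+c_{D_j}(U)-e,\\
c^{(j+1)}(U)-k_{j+1}&=2\big(c^{(j)}(U)-k_j\big)+c_{D_j}(U)-e.
\end{align*}
If $c_{Y_j}(U)<h$, these two numbers are equal by (a). If $c_{Y_j}(U)\geq h$, both are at least $2h-e\geq h$, again by (a). So $X'$ and $k_{j+1}$ satisfy (a) and (b) for the index $j+1$. Let $Y_{j+1}$ be the compression of $X'$ given by Proposition \ref{comp-prop}. It still satisfies (a), and it satisfies (b) because $g<h$.

Write $Y=Y_\ell$ and $k=k_\ell$, and let $\mu$ be the minimum of $c$. From (a) and (b) we get $0\leq h\mu-k\leq g$. If $c(U)=\mu$, then (a) gives $c_Y(U)\leq g$. If $c(U)>\mu$, then $hc(U)-k\geq h$, so that $c_Y(U)\geq h>(g+1)N^5$.

Finally, compute the layers of $Y$ with $r=g+1$, and let $\cS=\cS_{g+1}$. By Lemma \ref{layer-lemma}(1), every minimum cut is $\cS$-invariant. By Lemma \ref{layer-lemma}(2), no other cut is.

There are $\ell$ rounds. Each of them uses at most $h+1$ calls to Proposition \ref{aug-prop} and one call to Proposition \ref{comp-prop}, on networks of size at most $6hN^6+M$. So the algorithm is polynomial.
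\end{proof}

\begin{remark}\label{field-rmk}
All computations take place in the field generated by the input, and they do not change when the input is viewed over a larger field. So the same $\cS$ describes the minimum cuts over every extension of $F$. Since a minimum cut exists, the subspace $\sum_{l\geq0}\cS^ls$ lies in $\ker t$. It is the smallest minimum cut, and it is defined over the field of the input.
\end{remark}

\section{Proofs of Theorems \ref{kac-thm} and \ref{weight-thm}}\label{proof-sec}
For a representation $V$, we write $|V|=\bigoplus_xV(x)$. Subrepresentations of $V$ are regarded as subspaces of $|V|$.

\begin{prop}\label{alg-prop}
Let $V$ be a representation over a field $F$ and let $\theta$ be a weight. A polynomial algorithm computes the smallest subrepresentation maximizing $\theta(\dv U)$. If $V$ is $\theta$-semi-stable, it also computes a subalgebra $\cB_\theta\subseteq\End_F(|V|)$ whose submodules in $|V|$ are exactly the $\theta$-tight subrepresentations of $V$.
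\end{prop}

\begin{proof}
Let $W=Fs\oplus|V|\oplus Fs'$, and let $s^*$ and $t$ be the coordinates of $s$ and $s'$. The cuts are the subspaces $\widehat U=Fs\oplus U$, where $U$ is any subspace of $|V|$.

Let $D$ be the diagonal network whose entries are the projections onto the spaces $V(x)$ and the maps $V(a)$, all extended by zero to $W$. Then $c_D(\widehat U)=0$ if and only if $U$ is a subrepresentation.

For a vertex $x$, let $(v_i)$ be a basis of $V(x)$. Let $(v_i^*)$ be the dual basis, extended by zero to $W$. Let $E_x^+$ be the $1\times\beta(x)$ network with entries $w\mapsto s^*(w)v_i$, and let $E_x^-$ be the $\beta(x)\times1$ network with entries $w\mapsto v_i^*(w)s'$. For a subrepresentation $U$ we have
\[
c_{E_x^+}(\widehat U)=\beta(x)-\dim U(x),\qquad c_{E_x^-}(\widehat U)=\dim U(x).
\]
Put $P=\sum_{\theta(x)>0}\theta(x)\beta(x)$ and
\[
c=(P+1)c_D+\sum_{\theta(x)>0}\theta(x)c_{E_x^+}+\sum_{\theta(x)<0}|\theta(x)|c_{E_x^-}.
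\]
If $U$ is a subrepresentation, then $c(\widehat U)=P-\theta(\dv U)$, and this equals $P$ for $U=0$. If $U$ is not a subrepresentation, then $c(\widehat U)>P$. So the minimum cuts correspond to the subrepresentations maximizing $\theta(\dv U)$. Theorem \ref{cut-thm} and Remark \ref{field-rmk} give the first assertion.

If $V$ is $\theta$-semi-stable, the minimum cuts correspond to the $\theta$-tight subrepresentations. In particular, $Fs$ and $\ker t$ are minimum cuts. So the space $\cS$ of Theorem \ref{cut-thm} acts on $\ker t/Fs=|V|$. We take for $\cB_\theta$ the unital algebra generated by this action.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weight-thm}]
Part (1) is contained in Proposition \ref{alg-prop}. For (2), we may assume that $V$ is non-zero and $\theta$-semi-stable. The subobjects of $V$ in the category of $\theta$-semi-stable representations are the $\cB_\theta$-submodules of $|V|$.

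Thus $V$ is $\theta$-stable if and only if $|V|$ is a simple $\cB_\theta$-module. By Burnside's theorem, this means that $\dim\cB_\theta=n^2$. Likewise, $V$ is $\theta$-polystable if and only if $|V|$ is a semi-simple $\cB_\theta$-module, that is, if and only if the Jacobson radical $J_\theta$ of $\cB_\theta$ vanishes. In characteristic zero,
\[
J_\theta=\{b\in\cB_\theta\mid\tr(bb')=0\text{ for all }b'\in\cB_\theta\},
\]
which is computed by linear algebra.
\end{proof}

\begin{remark}
Theorem \ref{weight-thm}(1) also computes Harder--Narasimhan filtrations for a slope $\theta/\kappa$, where $\kappa$ has positive entries. The smallest maximizer $U$ of the weight $\kappa(\beta)\theta-\theta(\beta)\kappa$ is the term of the filtration built from the factors whose slope exceeds that of $V$. If $U=0$, then $V$ is semi-stable for this slope. Otherwise one continues with $U$ and $V/U$.
\end{remark}

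It remains to find the right weight. Call a weight $\theta\in\Sigma(V)$ \emph{generic for $V$} if every $\sigma\in\Sigma(V)$ vanishes on the dimension vectors of all $\theta$-tight subrepresentations of $V$.

\begin{lemma}\label{generic-lemma}
A polynomial algorithm finds a weight $\theta$ that is generic for $V$. This weight is zero only if $\Sigma(V)=\{0\}$.
\end{lemma}

\begin{proof}
The polytope $P=\Sigma(V)\cap[-1,1]^{Q_0}$ is defined by inequalities with integer coefficients of absolute value at most $n$. After clearing denominators, Theorem \ref{weight-thm}(1) provides the oracle required by Theorem \ref{gls-thm}. So we can maximize linear forms over $P$.

Suppose that we have found linearly independent vertices $\theta_1,\ldots,\theta_d$ of $P$, starting with $d=0$. Take a basis of the linear forms vanishing on them, and maximize each of these forms and its negative over $P$. Either we find a vertex outside the span of the $\theta_i$, and we add it to the list, or the $\theta_i$ span the same space as $\Sigma(V)$. The second case occurs after at most $|Q_0|$ additions. Vertices of $P$ have polynomial bit size, so this procedure is polynomial.

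Let $\theta$ be the sum $\theta_1+\cdots+\theta_d$ with denominators cleared. It is non-zero if $d>0$. If $U\leq V$ and $\theta(\dv U)=0$, then the non-positive numbers $\theta_i(\dv U)$ are all zero. Hence every element of $\Sigma(V)$ vanishes on $\dv U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kac-thm}]
Compute $\theta$ as in Lemma \ref{generic-lemma}.

(1) We claim that $V$ is locally semi-simple if and only if it is $\theta$-polystable. By Theorem \ref{git-thm}(2), the second condition implies the first. Conversely, suppose that $V=\bigoplus_iV_i$, where all $V_i$ are $\sigma$-stable. Then $\sigma\in\Sigma(V)$. Each $V_i$ is $\theta$-semi-stable, being a direct summand of $V$. A $\theta$-tight subrepresentation of $V_i$ is $\sigma$-tight because $\theta$ is generic, so it is $0$ or $V_i$. Hence each $V_i$ is $\theta$-stable, which proves the claim. The condition is tested by Theorem \ref{weight-thm}(2).

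(2) By \eqref{null-eq}, $V$ is nilpotent if and only if $\theta=0$.

(3) The subspaces $U_i=J_\theta^{\,i}|V|$ form a decreasing chain of $\theta$-tight subrepresentations. Each quotient $U_i/U_{i+1}$ is a semi-simple $\cB_\theta$-module, and hence $\theta$-polystable. At every vertex, choose a complement of $U_{i+1}$ in $U_i$. Let $\lambda(z)\in\GL(\beta)$, for $z\in K^*$, act by $z^i$ on the $i$-th complements. Then
\[
V_0=\lim_{z\to0}\lambda(z)V\cong\bigoplus_iU_i/U_{i+1}
\]
is the block diagonal part of $V$. It is $\theta$-polystable, so its $\SL(\beta)$-orbit is closed.

Let $f$ be a semi-invariant of weight $\sigma$. If $f(V)=0$, then $f$ vanishes on $\overline{\GL(\beta)V}$, and so $f(V_0)=0$. If $f(V)\neq0$, then $\sigma\in\Sigma(V)$, and so $\sigma$ vanishes on all $\dv U_i$. In this case $\chi_\sigma(\lambda(z))=1$, which gives $f(V_0)=f(V)$. Thus all $\SL(\beta)$-invariants agree at $V$ and $V_0$. Since invariants separate closed orbits, $V_0$ lies in the closed orbit of $\overline{\SL(\beta)V}$.
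\end{proof}

\section{Proof of Theorem \ref{pit-thm}}\label{pit-sec}

\subsection{From straight-line programs to representations}\label{hard-sec}
Fix a straight-line program $\alpha_1=1,\alpha_2,\ldots,\alpha_m$. We encode a number $\alpha$ by the line $L_\alpha=K(1,\alpha)\subseteq K^2$.

Take vertices $x_1,\ldots,x_{2m+1}$. Those of odd index will be sources, and those of even index will be sinks. Define a representation $V$ by $V(x_1)=V(x_{2m+1})=K$, by $V(x_{2i})=K^2$ for $1\leq i\leq m$, and by $V(x_{2i-1})=K^3$ for $2\leq i\leq m$. There is an arrow $x_1\to x_2$ acting by $\xi\mapsto(\xi,\xi)$, and an arrow $x_{2m+1}\to x_{2m}$ acting by $\xi\mapsto(\xi,0)$. For $2\leq i\leq m$, three arrows start at $x_{2i-1}$. They act on $(\xi,\eta,\zeta)\in K^3$ as follows:
\[
\begin{array}{c|ccc}
\text{instruction}&\text{to }x_{2j}&\text{to }x_{2k}&\text{to }x_{2i}\\ \hline
\alpha_i=\alpha_j\pm\alpha_k&(\xi,\eta)&(\xi,\zeta)&(\xi,\eta\pm\zeta)\\
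\alpha_i=\alpha_j\alpha_k&(\xi,\eta)&(\eta,\zeta)&(\xi,\zeta)
\end{array}
\]
Let $\theta(x_j)=(-4)^{2m+1-j}$. For $\varepsilon\in\{0,1\}$, let $u_\varepsilon$ be the dimension vector $(1,\ldots,1,\varepsilon)$.

\begin{lemma}\label{lex-lemma}
There is a unique subrepresentation $U\leq V$ maximizing $\theta(\dv U)$. It satisfies $U(x_{2i})=L_{\alpha_i}$ for all $i$. Its dimension vector is $u_0$ if $\alpha_m\neq0$, and $u_1$ if $\alpha_m=0$.
\end{lemma}

\begin{proof}
Define $U$ one vertex at a time, in the order $x_1,x_2,\ldots$. At a source, take the largest subspace that is mapped into the spaces already chosen at earlier sinks. At a sink, take the sum of the images of the spaces already chosen at earlier sources. The result is a subrepresentation.

We get $U(x_1)=K$ and $U(x_2)=L_1$. Inductively, $U(x_{2i-1})$ is spanned by $(1,\alpha_j,\alpha_k)$ for a sum or difference, and by $(1,\alpha_j,\alpha_j\alpha_k)$ for a product. In both cases $U(x_{2i})=L_{\alpha_i}$. Finally, $U(x_{2m+1})$ is $K$ if $\alpha_m=0$, and it is zero otherwise.

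Let $U'\neq U$ be a subrepresentation, and let $x_j$ be the first vertex where the two differ. Then $U'(x_j)\subsetneq U(x_j)$ if $x_j$ is a source, and $U'(x_j)\supsetneq U(x_j)$ if $x_j$ is a sink. Put $d=2m+1-j$. All spaces have dimension at most three, so
\[
\theta(\dv U)-\theta(\dv U')\geq4^d-3(4^{d-1}+\cdots+4+1)>0.\qedhere
\]
\end{proof}

\begin{example}
Let $\alpha_2=\alpha_1+\alpha_1$ and $\alpha_{i+1}=\alpha_i\alpha_i$ for $i\geq2$. All matrices of $V$ have entries $0$ and $1$, but $U(x_{2m})$ is spanned by $(1,2^{2^{m-2}})$. So the subrepresentation in Theorem \ref{weight-thm}(1) cannot in general be written down in binary in polynomial time.
\end{example}

We now enlarge $V$ to a representation $V'$ by adding a source $y$ and a sink $z$, with $V'(y)=V'(z)=K$. For every sink $x$, including $z$, add arrows $y\to x$ that send $1$ to the standard basis vectors of $V'(x)$. For every old source $x$, add arrows $x\to z$ that act by the coordinate functions. After adding arrows that act by zero, we may assume that the quiver $Q'$ of $V'$ has exactly four arrows from each source to each sink.

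Extend $\theta$ to weights $\theta_0$ and $\theta_1$ of $Q'$ by
\[
\theta_\varepsilon(y)=\theta(u_\varepsilon)-\theta(\dv V),\qquad\theta_\varepsilon(z)=-\theta(u_\varepsilon).
\]
Then $\theta_\varepsilon(\dv V')=0$. Looking at the first non-zero coordinates of $u_\varepsilon-\dv V$ and $u_\varepsilon$, as in the proof of Lemma \ref{lex-lemma}, we find that $\theta_\varepsilon(y)>0>\theta_\varepsilon(z)$. So $\theta_\varepsilon$ is positive at all sources and negative at all sinks.

\begin{lemma}\label{pad-lemma}
If $\alpha_m\neq0$, then $V'$ is $\theta_0$-semi-stable and $\theta_1$-stable. If $\alpha_m=0$, then $V'$ is neither $\theta_0$-semi-stable nor $\theta_1$-polystable.
\end{lemma}

\begin{proof}
Let $0\neq U'\neq V'$ be a subrepresentation. If $U'$ vanishes at all sources, then $\theta_\varepsilon(\dv U')<0$. If $U'(y)\neq0$, then $U'$ agrees with $V'$ at all sinks, and again $\theta_\varepsilon(\dv U')<0$. In the remaining case $U'(y)=0$ and $U'(z)=K$. The subrepresentations with this last property are the sums $U\oplus V'(z)$ with $U\leq V$, and for them
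\[
\theta_\varepsilon(\dv U')=\theta(\dv U)-\theta(u_\varepsilon).
\]
Note that $\theta(u_1)=\theta(u_0)+1$. If $\alpha_m\neq0$, Lemma \ref{lex-lemma} shows that the displayed number is at most $-\varepsilon$. This proves the first statement.

If $\alpha_m=0$, the same lemma gives a subrepresentation $U'$ of dimension vector $u_1+\ee_z$. We have $\theta_0(\dv U')=1$ and $\theta_1(\dv U')=0$. A complement of $U'$ would contain $V'(y)$, and hence also $V'(z)$, which is impossible. So $V'$ is not $\theta_1$-polystable.
\end{proof}

To deal with the problems whose input contains no weight, we add direct summands that force the weight. Let $\gamma$ be one of the dimension vectors
\begin{equation}\label{gamma-eq}
\ee_{x_j}+4\ee_{x_{j+1}}\quad(1\leq j\leq2m),\qquad u_\varepsilon+\ee_z.
\end{equation}
Then $\theta_\varepsilon(\gamma)=0$, and $\gamma(x)\gamma(x')\leq4$ for every source $x$ and sink $x'$. So there is a $\gamma$-dimensional representation $T_\gamma$ of $Q'$, with entries $0$ and $1$, in which the four arrows from $x$ to $x'$ span $\Hom_K(T_\gamma(x),T_\gamma(x'))$. A subrepresentation of $T_\gamma$ that is non-zero at some source agrees with $T_\gamma$ at all sinks. It follows that $T_\gamma$ is $\theta_\varepsilon$-stable. Let $V''_\varepsilon$ be the direct sum of $V'$ and the $T_\gamma$, for $\gamma$ in the list \eqref{gamma-eq}.

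\begin{lemma}\label{force-lemma}
The representation $V''_0$ is nilpotent if and only if $\alpha_m=0$. The representation $V''_1$ is locally semi-simple if and only if $\alpha_m\neq0$.
\end{lemma}

\begin{proof}
The quiver $Q'$ has $2m+3$ vertices. The vectors \eqref{gamma-eq}, together with $\dv V'$, are $2m+2$ linearly independent vectors. Every $\sigma\in\Sigma(V''_\varepsilon)$ vanishes on them, so $\sigma$ is a multiple of $\theta_\varepsilon$. The multiple is non-negative, because $V'(z)$ is a subrepresentation.

By \eqref{null-eq}, $V''_0$ is therefore nilpotent exactly when $V'$ is not $\theta_0$-semi-stable. The representation $V''_1$ is not semi-simple, so it is not polystable for the zero weight. By Theorem \ref{git-thm}(2), it is locally semi-simple exactly when $V'$ is $\theta_1$-polystable. Now apply Lemma \ref{pad-lemma}.
\end{proof}

\subsection{From representations to Brascamp--Lieb data}
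By Remark \ref{field-rmk}, the semi-stability of a representation with rational entries does not depend on whether we view it over $\QQ$, $\RR$ or $K$.

\begin{lemma}\label{bl-lemma}
Let $V\in\rep(Q,\beta)$ have rational entries, and let $\theta(\beta)=0$. One can construct in polynomial time a rational Brascamp--Lieb datum whose constant is finite if and only if $V$ is $\theta$-semi-stable. Each of its target spaces has dimension $\beta(x)$ for some $x\in Q_0$.
\end{lemma}

\begin{proof}
View $V$ over $\RR$ and let $H=|V|$. Our maps are the projections $\pi_x:H\to V(x)$ and the maps $B_a=\pi_{ha}+V(a)\pi_{ta}:H\to V(ha)$, for $a\in Q_1$. They are all surjective. Put
\[
T=1+\sum_x|\theta(x)|\beta(x),\qquad T'=T(1+n|Q_1|).
\]
For a subspace $U\subseteq H$, define
\[
\phi(U)=\sum_x\theta(x)\dim\pi_xU-T\sum_a(\dim B_aU-\dim\pi_{ha}U)-T'\Big(\sum_x\dim\pi_xU-\dim U\Big).
\]
The first sum is less than $T$. If $U\neq\bigoplus_x\pi_xU$, the last bracket is at least one, and so $\phi(U)<T+Tn|Q_1|-T'=0$.

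If $U=\bigoplus_x\pi_xU$, then $B_aU=\pi_{ha}U+V(a)\pi_{ta}U$. The terms of the middle sum are then non-negative, and they all vanish exactly when $U$ is a subrepresentation. Hence $\phi(U)=\theta(\dv U)$ for subrepresentations, and $\phi(U)<0$ for all other subspaces. In particular, $\phi(H)=0$.

Let $d_x$ be the number of arrows ending at $x$. Then
\[
\frac{\phi(U)}{T'}=\dim U-\sum_xp_x\dim\pi_xU-\sum_ap_a\dim B_aU,
\]
where $p_x=1-(\theta(x)+Td_x)/T'$ and $p_a=T/T'$. These exponents are positive, and the lemma follows from Theorem \ref{bl-thm}.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{pit-thm}]
We first reduce PIT to the five problems. By Theorem \ref{slp-thm}, it suffices to decide whether $\alpha_m=0$ for a straight-line program. All representations and weights of Section \ref{hard-sec} are constructed in polynomial time. Lemma \ref{pad-lemma} gives the reductions to (1) and (2), and Lemma \ref{force-lemma} gives those to (3) and (4). Applying Lemma \ref{bl-lemma} to $V'$ and $\theta_0$ gives a reduction to (5), with target spaces of dimension at most three.

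Conversely, a polynomial algorithm with rational input can be simulated in polynomial time with an oracle for PIT. Represent each field element as a quotient of two integers computed by one growing straight-line program. A field operation adds a bounded number of instructions to the program, and a zero test is one call to the oracle. By Theorems \ref{kac-thm} and \ref{weight-thm}, this handles (1)--(4).

For (5), regard the maps $B_j:H\to H_j$ as a representation of the quiver with one source and $m$ sinks. Let $d$ be a common denominator of the exponents, and take the weight with value $d$ at the source and $-dp_j$ at the $j$-th sink. Its bit size is polynomial. By Theorem \ref{bl-thm}, semi-stability for this weight is equivalent to finiteness of the constant.

The last assertion follows from Theorem \ref{slp-thm}, after repeating each randomized zero test often enough to make the total error probability small.
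\end{proof}

We end with two consequences. A \emph{dominant weight} of $\GL(\beta)$ is a tuple $\lambda$ of integer sequences $\lambda_1(x)\geq\cdots\geq\lambda_{\beta(x)}(x)$, for $x\in Q_0$. It lies in the \emph{moment cone} of $V$ if the irreducible module of highest weight $d\lambda$ occurs in $K[\overline{\GL(\beta)V}]$ for some $d\geq1$. For generalized Kronecker quivers, membership in this cone is the feasibility problem for operator scaling with prescribed marginals. The algorithms of \cite{Fra} solve that problem approximately, in time polynomial in the inverse of the error.

\begin{corollary}
For rational inputs written in binary, the following problems can be solved exactly in randomized polynomial time:
\begin{enumerate}
\item maximize a linear form over a Brascamp--Lieb polytope, or over the polytope $\Sigma(V)\cap[-1,1]^{Q_0}$;
\item decide whether a dominant weight lies in the moment cone of $V$.
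\end{enumerate}
\end{corollary}

\begin{proof}
(1) The simulation above returns the dimension vector of a maximizing subrepresentation. So it provides the oracle of Theorem \ref{gls-thm}.

(2) We use the flag extension of \cite{DW}. At each vertex $x$, with $b=\beta(x)$, attach a path $(x,1)\to\cdots\to(x,b-1)\to(x,b)=x$, and give $(x,i)$ the dimension $i$. Put $\theta_\lambda(x,i)=\lambda_i(x)-\lambda_{i+1}(x)$, where $\lambda_{b+1}(x)=0$. Let $\mathbb A$ be the affine space of matrices on the new arrows. By Cauchy's formula, the multiplicity of the module of highest weight $d\lambda$ in $K[\overline{\GL(\beta)V}]$ equals the dimension of the space of semi-invariants of weight $d\theta_\lambda$ on $\overline{\GL(\beta)V}\times\mathbb A$.

Such a semi-invariant is non-zero exactly when it is non-zero on $\{V\}\times\mathbb A$. By Theorem \ref{git-thm}(1), $\lambda$ therefore lies in the moment cone if and only if $V$, extended by matrices of indeterminates on the new arrows, is $\theta_\lambda$-semi-stable. Run the algorithm of Theorem \ref{weight-thm}(1) over the field of rational functions in these indeterminates, representing its elements by pairs of circuits. Each zero test is then an instance of PIT.
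\end{proof}

\end{document}
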